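\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Eff}{Eff}

\title[A uniform degree gap on orthogonal Shimura varieties]{A sharp Hodge index theorem and a uniform degree gap on orthogonal Shimura varieties}
\author{Claude}
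\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an orthogonal Shimura variety of dimension $n\ge5$ over a totally real field, or any compact quotient of the domain of type IV of that dimension.
We prove that every prime divisor of degree less than $c_n\Vol(X)$ is a special divisor, where $c_n>0$ depends only on $n$.
We also determine the Lefschetz decomposition of small divisors: if the total degree of a family of prime divisors is small compared with $\Vol(X)$, then their normalized primitive parts are almost orthonormal.
As applications, we obtain a cone theorem for pseudo-effective divisors and bounds, independent of field and level, for the factorization of modular forms.
In higher codimension we show that totally geodesic submanifolds are isolated by their canonical degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Noether--Lefschetz type theorems of \cite{BMM} and \cite{BLMM}, the second cohomology of an orthogonal Shimura variety is spanned by classes of special divisors.
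Bruinier and Zuffetti \cite{BZ} described the Lefschetz decomposition of such classes. Their degrees are the coefficients of an Eisenstein series, and their primitive parts are the coefficients of a cusp form.

These results allow linear combinations with arbitrary signs, so they do not distinguish special divisors from other divisors.
In this paper we show that the first term of the Lefschetz decomposition already does so, whenever it is small.
The threshold depends only on the dimension.
The argument does not rest on cusps, Fourier expansions or Hecke operators, and it applies to all compact quotients.

\subsection{Degrees and primitive parts}
Let $V$ be a real quadratic space of signature $(n,2)$, with $n\ge5$, and let $D$ be the associated domain of type IV.
Let $\Gamma\subset\mathrm O^+(V)$ be a lattice that is either cocompact or commensurable with the isometry group of an integral lattice in $V$.
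We call $X=\Gamma\backslash D$ an \emph{orthogonal Shimura variety}.
This includes the varieties of all levels attached to quadratic spaces over totally real fields with one indefinite place.

A prime divisor on $X$ is \emph{special} if it is the image of a hyperplane $D_v=D\cap v^\perp$, for a positive vector $v\in V$.
If $\Gamma$ comes from a quadratic space over a totally real field, then the line $\RR v$ is rational by Borel's density theorem. We thus recover the irreducible components of the usual special divisors.

Let $\omega$ be the first Chern form of the Hodge bundle. We put
\[
\Vol(X)=\int_X\omega^n,\qquad \deg Z=\int_Z\omega^{n-1}.
\]
In cohomological statements we assume that $\Gamma$ is torsion-free, and we identify $H^2(X)$ with the $L^2$-cohomology $H^2_{(2)}(X)$ as in \cite{BLMM} and \cite{BZ}.
The Lefschetz decomposition of a divisor is
\[
[Z]=\frac{\deg Z}{\Vol(X)}\,[\omega]+[Z]_0 .
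\]
Primitive $(1,1)$-classes carry the Hodge norm $\|\alpha\|^2=-\int_X\alpha\wedge\overline\alpha\wedge\omega^{n-2}$.

\subsection{The main results}

\begin{thm}\label{thm:gap}
For every $n\ge5$ there exists $c_n>0$ with the following property.
If $X$ is an orthogonal Shimura variety of dimension $n$ and $Z\subset X$ is a prime divisor with
\[
\deg Z<c_n\Vol(X),
\]
then $Z$ is special.
\end{thm}

There is no assumption on the singularities of $Z$.
The linear order is optimal. Indeed, a general very ample divisor stays irreducible in all finite \'etale covers, with constant ratio $\deg Z/\Vol(X)$.
On the other hand, for the components of a special divisor this ratio tends to zero along the congruence tower.

The Hodge index theorem says that $\|[Z]_0\|^2\ge0$.
For small divisors we compute this number asymptotically, together with all mutual inner products.

\begin{thm}\label{thm:index}
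For every $n\ge5$ and $\eta>0$ there exists $\varepsilon>0$ with the following property.
If $Z_1,\dots,Z_r$ are distinct prime divisors on an orthogonal Shimura variety $X$ of dimension $n$, and $\sum_i\deg Z_i\le\varepsilon\Vol(X)$, then
\[
(1-\eta)\sum_i|a_i|^2\deg Z_i\le\Big\|\sum_ia_i[Z_i]_0\Big\|^2\le(1+\eta)\sum_i|a_i|^2\deg Z_i
\]
for all $a_1,\dots,a_r\in\CC$.
\end{thm}

Note that $r$ is arbitrary.
In particular, the support of every non-trivial cohomological relation among prime divisors and $\omega$ has degree at least a constant times $\Vol(X)$.

The closest earlier work is that of Fr\k{a}czyk and Lowe \cite{FL}.
They obtain linear volume bounds for minimal submanifolds of small codimension in certain locally symmetric spaces, by comparing a monotonicity formula with the decay of matrix coefficients.
We use the same comparison.
In our case the two exponents are equal, and special divisors violate any linear bound, so the problem is to classify the exceptions.
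Special divisors of \emph{large} degree were studied by M\"oller--Toledo \cite{MT} and Koziarz--Maubon \cite{KM}.

Let us outline the proof.
Given a sequence of divisors with $\deg Z/\Vol(X)\to0$, we form a limit in the spirit of Benjamini--Schramm convergence \cite{ABB}, weighted by the square of the local mass.
The equality of the two exponents forces a particular spherical representation to occur in the limit.
From it we construct a form of bidegree $(n-1,n-1)$ that is \emph{positive} and \emph{exact}.
The limit current must be supported where this form degenerates, and we show that this locus is a single hyperplane.
This gives Theorem~\ref{thm:index}.

It remains to exclude divisors that are very close to hyperplanes at most points without being special.
Their second fundamental form is a non-zero holomorphic section of a line bundle, and the logarithm of its norm is insensitive to its size.
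We integrate that logarithm against the closed form used by Mok \cite{Mok} in his proof of Hermitian metric rigidity.
The resulting inequality contradicts Theorem~\ref{thm:index}.

\subsection{Applications of geometric interest}
Peterson \cite[Question 3.19]{Pe} asked whether special divisors generate the effective cone of the moduli space of K3 surfaces.
The cone they generate was studied in \cite{BM}, and criteria for their extremality were given in \cite{BFZ}.
We show that they account for the whole pseudo-effective cone $\overline{\Eff}(X)\subset H^{1,1}(X,\RR)$ outside a round cone of fixed aperture.

\begin{cor}\label{cor:cone}
Let $\mathcal R$ be the cone of real $(1,1)$-classes $t[\omega]+\alpha_0$, with $\alpha_0$ primitive, such that $t\ge0$ and $\|\alpha_0\|^2\le(1+c_n^{-1})\,t^2\Vol(X)$.
There are finitely many special divisors $Z_1,\dots,Z_r$ such that
\[
\overline{\Eff}(X)=\big(\overline{\Eff}(X)\cap\mathcal R\big)+\sum_{i=1}^r\RR_{\ge0}[Z_i].
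\]
\end{cor}

\begin{cor}\label{cor:factor}
Let $X$ be an orthogonal Shimura variety of dimension $n\ge5$, with $\Gamma$ torsion-free.
\begin{enumerate}
\item The divisor of a non-zero holomorphic modular form of weight $k$ has at most $k/c_n$ non-special components, counted with multiplicity.
\item The preimage of a non-special prime divisor $Z$ in a connected finite \'etale cover of $X$ has at most $\deg Z/(c_n\Vol(X))$ irreducible components.
\end{enumerate}
\end{cor}

For smooth compact subvarieties, the second half of the proof has an algebraic version, which works in higher codimension.

\begin{thm}\label{thm:pinch}
There exists $\delta_n>0$, depending only on $n$, with the following property.
Let $Y$ be a connected compact complex manifold of dimension $d\ge(n+3)/2$, holomorphically immersed in a smooth orthogonal Shimura variety of dimension $n$.
Then either $Y$ is totally geodesic and $K_Y\cdot\omega^{d-1}=d\int_Y\omega^d$, or
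\[
K_Y\cdot\omega^{d-1}\ge(d+\delta_n)\int_Y\omega^d .
\]
\end{thm}

\subsection{Constraints on dimension and codimension}
The hypothesis $n\ge5$ makes the critical spherical parameter regular; see Section~\ref{sec:sph}.
The constant $c_n$ comes from a compactness argument, and we do not give a value for it.
In codimension at least $2$ the literal analogue of Theorem~\ref{thm:gap} is false, since a small special divisor contains small non-special subvarieties.
One may ask whether a subvariety of small codimension and small degree always lies in a special divisor. We do not prove this.

\section{Orthogonal Shimura varieties and their divisors}

In this section we fix notation, and express intersection numbers of divisors as integrals of locally defined quantities.
The letters $c$ and $C$ denote positive constants.

\subsection{The domain of type IV}
Let $G=\mathrm{SO}^0(V)$.
The domain $D$ is a component of
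\[
\{[z]\in\PP(V_\CC):(z,z)=0,\ (z,\bar z)<0\}.
\]
The Hodge bundle $\cL$ is the tautological bundle, with $\|z\|^2=-(z,\bar z)$.
We write $dd^c=\frac i{2\pi}\partial\bar\partial$, so that $\omega=-dd^c\log\|z\|^2$.
The Laplacian is normalized by $n\,dd^cf\wedge\omega^{n-1}=(\Delta f)\,\omega^n$.

The tangent bundle is $\cW\otimes\cL^{-1}$, where $\cW=\cL^\perp/\cL$.
Choosing $\|z\|=1$, we identify the tangent space at $[z]$ with $\cW_z=\{z,\bar z\}^\perp$, which is stable under complex conjugation.
The bilinear form induces a holomorphic section $Q$ of $\Sym^2\Omega\otimes\cL^{-2}$.
A tangent vector $w$ is \emph{null} if $Q(w)=0$.
It is then tangent to a \emph{minimal disc}, namely the intersection of $D$ with a projective line contained in the quadric.
The bisectional curvature is
\begin{equation}\label{eq:curv}
R(a,\bar a,b,\bar b)=-|a|^2|b|^2-|(a,\bar b)|^2+|(a,b)|^2 ;
\end{equation}
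see \cite{Mok}.
It is non-positive. If $b\ne0$ is null, then it vanishes exactly for $a\in\CC\bar b$.

We use tube coordinates $(t,\tau,u)\in\CC\times\CC\times\CC^{n-2}$, in which $Q=dt\,d\tau-\sum du_j^2$ up to a constant, and $D$ is given by
\[
y_1:=\im t-|\im u|^2/\im\tau>0,\qquad y_2:=\im\tau>0 .
\]
Then $\omega=-dd^c\log(y_1y_2)$, and $\omega^n$ is a constant multiple of $(y_1y_2)^{-n}$ times Lebesgue measure.
Let $K\subset G$ be the stabilizer of $o=(i,i,0)$.
We normalize Haar measure on $G$ so that it induces $\omega^n$ on $D$.

\subsection{Regularization of currents}
We refer to \cite{De} for standard facts on currents.
Let $\cC$ be the cone of closed positive $(1,1)$-currents on $D$, with the weak topology. It is a Polish space.
Every $T\in\cC$ can be written as $dd^c\varphi$, with $\varphi$ plurisubharmonic on $D$.
On a given ball, potentials can be chosen with $L^1$-norm bounded by a constant times the mass of $T$ on a larger ball. They can be chosen to converge in $L^1$ when the currents converge.

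Fix a smooth radial probability kernel $\chi_0$ on $D$, positive at the origin and supported in radius $1/2$. Let $\chi=\chi_0*\chi_0$.
We define
\[
T^\flat=dd^c(\chi*\varphi),\qquad m_T=\Delta(\chi*\varphi)=n\,\chi*(T\wedge\omega^{n-1})\ge0 .
\]
Since $\chi*$ fixes harmonic functions, these are independent of $\varphi$.
They are smooth, and depend continuously and $G$-equivariantly on $T$.
The form $T^\flat$ need not be positive. In fact,
\begin{equation}\label{eq:model}
[D_v]^\flat|_{D_v}=-\omega\qquad\text{and}\qquad m_{[D_v]}|_{D_v}=m_0
\end{equation}
for a constant $m_0>0$.
To see this, write $\log|(z,v)|^2=g+\log\|z\|^2$.
The function $\chi*g$ is invariant under the stabilizer of $v$, hence constant on $D_v$.
The function $\log\|z\|^2$ has constant Laplacian, so convolution changes it by a constant.

From now on $\Gamma$ is a torsion-free subgroup of $G$, unless stated otherwise. We identify divisors and currents on $X$ with their lifts to $D$.
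Let $\mu_T(x)$ be the mass of $T$ in the ball of radius $2$ around $x\in D$.
It dominates $m_T(x)$ and $|T^\flat(x)|$, and is dominated by the integral of $m_T$ over the ball of radius $3$, up to constants.
Put
\[
N(T)^2=\int_Xm_T^2\,\omega^n,\qquad E(T)=m_0^{-1}\int_Xm_T\,T\wedge\omega^{n-1}.
\]
Since $\chi=\chi_0*\chi_0$, the number $E(T)$ is a constant multiple of $\|\chi_0*(T\wedge\omega^{n-1})\|_2^2$. Hence
\begin{equation}\label{eq:NE}
c\,N(T)^2\le E(T)\le C\,N(T)^2,
\end{equation}
with constants depending only on $n$.
For a prime divisor $Z$, Lelong's lower bound for the area gives
\begin{equation}\label{eq:lelong}
m_Z\ge c\ \text{ on } Z,\qquad\text{and therefore}\qquad E(Z)\ge c\deg Z .
\end{equation}

\begin{lemma}\label{lem:L2}
If $Z$ is a prime divisor on $X$, then $N(Z)<\infty$.
\end{lemma}

\begin{proof}
Only the non-compact case needs an argument.
Choose a non-zero cusp form $F$ vanishing on $Z$, scaled so that $\|F\|\le1$.
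The function $\log\|F\|$ is non-positive, and its Laplacian is bounded below.
By the mean value inequality,
\[
\mu_Z(x)\le C\big(1+\big|\log\|F(x')\|\big|\big)
\]
for every $x'$ within a fixed distance from $x$.

Since $n\ge5$, the rational Witt index is $2$.
So $X$ is covered by finitely many Siegel sets which, in suitable tube coordinates, have bounded real parts and satisfy $|\im u|\le Cy_2$, $y_2\ge c$ and $y_1\ge cy_2$.
Bounded real translations move the points of such a set by a bounded distance.
The integral formula for one non-zero Fourier coefficient of $F$ then gives a translate $x'$ with $\log\|F(x')\|\ge-Cy_1$.
Thus $\mu_Z\le Cy_1$, and the lemma follows from the convergence of $\int y_1^{2-n}y_2^{-2}\,dy_1dy_2$.
\end{proof}

In particular, $\mu_{Z'}$ is integrable on $Z$ for all prime divisors $Z$ and $Z'$.

\subsection{Intersection numbers}
Convolving compactly supported functions with $\chi$, we obtain cutoff functions $\psi_R$ on $X$ that increase to $1$, are eventually equal to $1$ on each compact set, and have uniformly bounded $dd^c\psi_R$.

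We have $Z^\flat-Z=dd^c(\chi*\varphi-\varphi)$, and the local $L^1$-norm of $\chi*\varphi-\varphi$ is at most $C\mu_Z$.
So $Z^\flat$ is an $L^2$-representative of $[Z]$, and Stokes' theorem with the cutoffs $\psi_R$ gives
\[
Z\cdot Z':=\int_XZ^\flat\wedge Z'^\flat\wedge\omega^{n-2}=\int_ZZ'^\flat\wedge\omega^{n-2}.
\]
We metrize $\cO(Z)$ by requiring that its canonical section $s$ satisfy $\log\|s\|^2=\varphi-\chi*\varphi$.
The Chern form of this metric is $Z^\flat$.

\begin{lemma}\label{lem:flux}
Let $Z,Z'$ be prime divisors, let $\mathcal E$ be a homogeneous Hermitian vector bundle, and let $a\ge1$.
Let $S\not\equiv0$ be a holomorphic section of $\mathcal E\otimes\cO(aZ')$ on $Z$, given by a fixed polynomial in the jets of the canonical section of $\cO(Z')$.
Then the measure $dd^c\log\|S\|^2\wedge\omega^{n-2}$ on $Z_{\rm reg}$ has integrable negative part, and its total mass is at most $0$.
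\end{lemma}

\begin{proof}
Let $h=\log\|S\|^2$.
Use a local equation of $Z'$ whose logarithmic modulus has $L^1$-norm at most $C\mu_{Z'}$.
Cauchy's estimates give $h\le\kappa$, where $\kappa$ is a continuous function, integrable on $Z$, that dominates $C(1+\mu_{Z'})$.
On a resolution of $Z$ we also have $dd^ch\ge-\kappa\omega$.

The same inequalities hold for $h_l=\max(h,-l)$, which is integrable.
By dominated convergence,
\[
\int\psi_R\,dd^ch_l\wedge\omega^{n-2}=\int h_l\,dd^c\psi_R\wedge\omega^{n-2}\longrightarrow0 .
\]
Hence the positive measure $(dd^ch_l+\kappa\omega)\wedge\omega^{n-2}$ has mass $\int_Z\kappa\,\omega^{n-1}$.
Mass cannot increase as $l\to\infty$, or under restriction to $Z_{\rm reg}$.
\end{proof}

\begin{cor}\label{cor:lower}
If $Z\ne Z'$ are prime divisors, then $Z\cdot Z'\ge0$ and $Z\cdot Z\ge-\deg Z$.
\end{cor}

\begin{proof}
For the first inequality, apply Lemma~\ref{lem:flux} to the canonical section of $\cO(Z')$.
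For the second, apply it to the section $ds$ of $\Omega\otimes\cO(Z)$ on $Z$.
If $a$ is tangent to $Z$ and $b$ is a unit normal, then $-R(a,\bar a,b,\bar b)\le|a|^2$ by \eqref{eq:curv}.
Therefore $dd^c\log\|ds\|^2\ge-\omega-Z^\flat$ on $Z_{\rm reg}$.
\end{proof}

\section{Spherical functions and positive exact forms}\label{sec:sph}

In this section we isolate the non-trivial spherical representation with the slowest decay along minimal discs. We then attach differential forms to its positive vectors.

\subsection{The critical parameter}
The functions $e_{a,b}=y_1^ay_2^b$ transform by characters under a minimal parabolic subgroup $P\subset G$.
They are joint eigenfunctions of the invariant differential operators, with Harish-Chandra parameter
\[
(\alpha,\beta)=\Big(a-\frac{n-1}2,\ b-\frac12\Big).
\]
The Weyl group acts by signed permutations, and $\Delta$ has eigenvalue $\alpha^2+\beta^2-((n-1)^2+1)/4$.
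The \emph{critical parameter} is
\[
\sigma=\Big(\frac{n-3}2,\frac12\Big),\qquad e_\sigma=y_1^{n-2}y_2 .
\]
It is strictly dominant, since $n\ge5$.

For a function $f$, let $H_f$ be its Levi form, and let $Af$ be the Hermitian form $x\mapsto H_f(x)-H_f(\bar x)$ on $\cW_z$.
Let $w$ be a unit vector along $\partial_t$ at $o$. Then $\bar w$ is along $\partial_\tau$.
If $x=x_1w+x_2\bar w+x_0$ is an orthogonal decomposition, then at $o$
\[
H_{e_{a,b}}(x)=a(a-1)|x_1|^2+b(b-1)|x_2|^2+\re(\gamma x_1\bar x_2)-a|x_0|^2
\]
for some constant $\gamma$.
The last two terms do not change under $x\mapsto\bar x$.
By $P$-equivariance, at every point
\begin{equation}\label{eq:A}
Ae_{a,b}(x)=(a-b)(a+b-1)\big(|(x,\bar w)|^2-|(x,w)|^2\big)\,e_{a,b}.
\end{equation}

\begin{lemma}\label{lem:unitary}
Let $(\alpha,\beta)$, with $\re\alpha\ge\re\beta\ge0$, be the parameter of a non-trivial irreducible unitary spherical representation of $G$.
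Then $\re(\alpha+\beta)\le n/2-1$, and either $(\alpha,\beta)=\sigma$ or $\re\alpha<(n-3)/2$.
Moreover, $A^*A$ has eigenvalue $0$ at $\sigma$.
\end{lemma}

This is a small part of the known description of the spherical unitary dual; cf.\ \cite{KS}. We give a direct proof.

\begin{proof}
Let $q=n/2-1$.
The eigenvalue of $A^*A$ is a Weyl-invariant polynomial of degree at most $4$.
By \eqref{eq:A} it vanishes when $\alpha\pm\beta=-q$.
It is non-zero, and non-negative at imaginary parameters. So it is a positive multiple of
\begin{equation}\label{eq:p1}
\big((\alpha+\beta)^2-q^2\big)\big((\alpha-\beta)^2-q^2\big).
\end{equation}
This vanishes at $\sigma$.

Let $\square f$ be the $Q$-trace of the $(2,0)$-part of the covariant Hessian of $f$. It is a section of $\cL^2$.
The function $y_1$ is invariant under the subgroup $\mathrm{SL}_2(\RR)$ acting on $\tau$ by fractional linear transformations.
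The rotations in that subgroup fix $o$ and act non-trivially on $\cL_o^2$. Hence $\square e_{a,0}=0$.
As before, the eigenvalue of $\square^*\square$ is a positive multiple of
\begin{equation}\label{eq:p2}
(\alpha^2-\tfrac14)(\beta^2-\tfrac14).
\end{equation}

In a non-trivial unitary representation, \eqref{eq:p1} and \eqref{eq:p2} are non-negative and $\Delta$ is negative.
In particular, $\alpha^2$ and $\beta^2$ are real or complex conjugate.
If they are not real, then $\beta=\bar\alpha$, and \eqref{eq:p1} gives $2\re\alpha\le q<n-3$.
If $\re\alpha\le1/2$, there is nothing to prove.
In the remaining case $\alpha>1/2$ is real, and \eqref{eq:p2} gives $\beta\ge1/2$.
The inequality $\alpha-\beta\ge q$ would make $\Delta$ non-negative.
So \eqref{eq:p1} gives $\alpha+\beta\le q$, and the claim follows.
\end{proof}

Let $M_s$ be the radial operator that averages over the $K$-orbit of $(ie^s,i,0)$.
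Thus $M_sf(x)$ is the mean of $f$ over the circles of Euclidean radius $\tanh(s/2)$ in all minimal discs centered at $x$.
Let $\phi_\lambda(s)$ be its eigenvalue at the parameter $\lambda$, a value of the spherical function.

\begin{lemma}\label{lem:decay}
We have $ce^{-s}\le\phi_\sigma(s)\le Ce^{-s}$ for $s\ge0$.
On the $K$-fixed vectors of a unitary representation without invariant vectors, $-\Delta\ge n-2$ and $\|M_s\|\le\phi_\sigma(s)$.
As $s\to\infty$, the operators $\phi_\sigma(s)^{-1}M_s$ converge strongly to the projection onto the $\sigma$-eigenspace.
\end{lemma}

\begin{proof}
For real dominant $\lambda=(\alpha,\beta)$, the function $\phi_\lambda(s)$ is comparable to $e^{(\alpha-(n-1)/2)s}$ times a power of $1+s$. That power is absent when $\lambda$ is strictly dominant \cite[Theorem 3.4]{NPP}.

By Lemma~\ref{lem:unitary}, the real part of a non-trivial unitary parameter $\lambda$ lies in the convex hull of the Weyl orbit of $\sigma$.
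This gives the bound for $\Delta$.
Harish-Chandra's integral formula and H\"older's inequality give $|\phi_\lambda|\le\phi_{\re\lambda}\le\phi_\sigma$.
Finally, $\phi_\lambda(s)=o(e^{-s})$ if $\lambda\ne\sigma$.
The last assertion follows by dominated convergence in the spectral decomposition.
\end{proof}

\subsection{The form attached to a positive eigenfunction}

\begin{prop}\label{prop:B}
To every non-negative $\sigma$-eigenfunction $f$ on $D$ one can attach a smooth $(2n-3)$-form $\eta_f$, depending linearly, measurably and $G$-equivariantly on $f$, with the following properties.
\begin{enumerate}
\item We have $|\eta_f|+|d\eta_f|\le Cf$, and $B_f=d\eta_f$ is a positive $(n-1,n-1)$-form.
\item If $f\ne0$ and $Af=0$, then $B_f$ is strictly positive outside at most one hyperplane $D_v$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the closed positive form
\[
B_0=y_2^{1-n}\,(i\,d\tau\wedge d\bar\tau)\wedge\bigwedge_j(i\,du_j\wedge d\bar u_j).
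\]
Its kernel is the direction $\partial_t$, which is preserved by $P$. Also $\omega\wedge B_0$ is a constant multiple of $e_\sigma\omega^n$.
So $B_0$ transforms under $P$ by the same character as $e_\sigma$, and the Casimir operator has the same non-zero eigenvalue on both.
By Kuga's lemma, $B_0$ is an eigenform of the Hodge Laplacian with non-zero eigenvalue.
Hence $B_0=d\eta_0$, where $\eta_0$ is a multiple of $d^*B_0$.
The form $\eta_0$ has the same transformation law, so that $|\eta_0|=Ce_\sigma$.

By Karpelevich's theorem \cite{Ka} (see also \cite[Chapter XIII]{GJT}), there is a unique positive measure $\nu$ on $K/(K\cap P)$ such that $f=\int k\cdot e_\sigma\,d\nu(k)$.
We put $\eta_f=\int k\cdot\eta_0\,d\nu(k)$.
Equivariance and measurability follow from the uniqueness of $\nu$. This proves (1).

The discs on which $(\tau,u)$ is constant lie on lines meeting $\PP(I_\CC)$, for a fixed real isotropic plane $I\subset V$.
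Let $\|z\|=1$.
For each $k$, the line $kI_\CC\cap z^\perp$ is spanned by a vector $z+w_k$, where $w_k\in\cW_z$ is a unit vector. This $w_k$ spans the kernel of $k\cdot B_0$ at $[z]$.
We identify covectors with elements of $\cW_z$ by the bilinear form. Then $B_f$ corresponds, up to a positive constant, to the Hermitian form
\[
b_z(x,x')=\int(w_k,x)\,\overline{(w_k,x')}\;(k\cdot e_\sigma)(z)\,d\nu(k).
\]

Assume that $f\neq 0$ and $Af=0$.
By \eqref{eq:A} we have $b_z(\bar x,\bar x)=b_z(x,x)$, so $b_z$ is real on real vectors.
Let $U\subset V$ be the space of vectors orthogonal to $kI$ for all $k$ in the support of $\nu$.
The kernel of $b_z$ is spanned by real vectors.
Such a vector is orthogonal to $z+w_k$ and to its conjugate, and these span $kI_\CC$.
Therefore
\begin{equation}\label{eq:kernel}
\ker b_z\subseteq(U\cap z^\perp)_\CC .
\end{equation}

Let now $v,v'\in U$, and let $v_0,v_0'$ be their projections to $\cW_z$, which are real.
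Since $(w_k,v_0)=-(z,v)$, we find
\[
b_z(v_0,v_0')=f(z)\,(z,v)\,\overline{(z,v')} .
\]
This is real for every $z$, and $f>0$.
If $v'\ne0$, then the meromorphic function $(z,v)/(z,v')$ is real, hence constant.
So $\dim U\le1$, and (2) follows from \eqref{eq:kernel}.
\end{proof}

\section{Limits of concentrated currents}

Let $X_j=\Gamma_j\backslash D$ be orthogonal Shimura varieties of dimension $n$.
Let $T_j$ be a non-zero closed positive $(1,1)$-current on $X_j$ with $N(T_j)<\infty$, and put $\deg T_j=\int T_j\wedge\omega^{n-1}$.

\begin{defi}
The sequence $(T_j)$ is \emph{concentrated} if $(\deg T_j)^2=o\big(N(T_j)^2\Vol(X_j)\big)$.
A function $F$ on $\cC$ is \emph{quadratic} if $F(tT)=t^2F(T)$ for all $t\ge0$.
\end{defi}

The following result says that concentrated currents look locally like multiples of a single hyperplane.

\begin{thm}\label{thm:limit}
Let $(T_j)$ be concentrated.
If $F$ is a continuous quadratic function on $\cC$ that vanishes at every $[D_v]$, then
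\[
I_j(F):=N(T_j)^{-2}\int_{\Gamma_j\backslash G}F(g^{-1}T_j)\,dg\longrightarrow0 .
\]
\end{thm}

\begin{proof}
We may pass to subsequences freely.

\emph{Step 1: the limit representation.}
Let $(x_i)_{i\ge1}$ be dense in $D$, and put $p(T)^2=\sum_i2^{-i}m_T(x_i)^2$.
The set $\cC_1=\{p\le1\}$ is compact, because $p$ is lower semicontinuous and controls all local masses.
The measure $N(T_j)^{-2}p(g^{-1}T_j)^2dg$ has mass $1$.
Push it forward to $\cC_1$ by $g\mapsto g^{-1}T_j/p(g^{-1}T_j)$.
The integral of a quadratic function $F$ against the resulting measure is $I_j(F)$.
Let $I$ denote integration against a weak limit of these probability measures.
It is enough to prove that $I$-almost every $T$ is a multiple of some $[D_v]$.

The functional $I$ is $G$-invariant on continuous quadratic functions.
These include the functions $m_T(x)^2\,\theta\big(T/m_T(x)\big)$ with $\theta$ bounded and continuous.
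Finite Borel measures on a Polish space are determined by bounded continuous functions. So $I$ is $G$-invariant on all non-negative Borel quadratic functions.

Let $\cH$ be the Hilbert space of Borel functions $\Phi$ on $\cC$, homogeneous of degree one, with $I(|\Phi|^2)<\infty$.
It is a unitary representation of $G$.
Every continuous homogeneous function of degree one belongs to $\cH$. Such functions are dense, and so the representation is continuous.
A $K$-fixed vector $\Phi$ assigns to almost every $T$ the function $\Phi_T(go)=\Phi(g^{-1}T)$ on $D$.

Let $m\in\cH$ be the unit vector $T\mapsto m_T(o)$.
Apply Lemma~\ref{lem:decay} to the complement of the constants in $L^2(\Gamma_j\backslash G)$.
Since $(T_j)$ is concentrated, we obtain $\langle M_sm,m\rangle\le\phi_\sigma(s)$ in the limit.
Letting $s\to\infty$, we see that $m$ is orthogonal to the $G$-invariant vectors.

\emph{Step 2: a positive eigenfunction.}
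Let $f$ be the $\sigma$-component of $m$.
By Lemma~\ref{lem:decay} it is the limit of $\phi_\sigma(s)^{-1}M_sm$, so $f\ge0$.
For almost every $T$, the function $f_T$ is a smooth non-negative $\sigma$-eigenfunction on $D$.
Moreover $Af_T=0$, because $\|Af\|^2=\langle A^*Af,f\rangle=0$ by Lemma~\ref{lem:unitary}.

We claim that $f_T\ne0$ for almost every $T\ne0$.
The set $\{f_T=0\}$ is invariant under $G$ and under scaling.
Let $m'$ be the product of $m$ with its indicator function.
Then $m'$ has no invariant component and no $\sigma$-component.
For $T=dd^c\varphi$, put
\[
J_s(T)=\big((M_{s+1}-M_s)(\chi*\varphi)\big)(o).
\]
This is independent of $\varphi$, and defines a smooth vector of $\cH$ with $\Delta J_s=(M_{s+1}-M_s)m$.
By Lemma~\ref{lem:decay},
\begin{equation}\label{eq:small}
\langle J_s,m'\rangle=\big\langle m,(M_{s+1}-M_s)\Delta^{-1}m'\big\rangle=o(e^{-s}).
\end{equation}

On the other hand, $\varphi$ is subharmonic on minimal discs.
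Hence $M_s(\chi*\varphi)(o)=\chi*(M_s\varphi)(o)$ is a non-decreasing convex function of $\log\tanh(s/2)$.
It follows that $J_s\ge ce^{-s}J_1\ge0$ for $s\ge1$.
Together with \eqref{eq:small}, this gives $\langle J_1,m'\rangle=0$.
If $J_1(T)=0$, then the same convex function is constant for $0\le s\le2$, and its Taylor expansion at $s=0$ gives $m_T(o)=0$.
Thus $m'=0$.
By $G$-invariance, the claim follows.

\emph{Step 3: the support of $T$.}
Average the currents $T\wedge\eta_{f_T}$ and $T\wedge B_{f_T}$ over $T$, using $I$.
Both depend quadratically on $T$.
Their local masses are $I$-integrable, by Proposition~\ref{prop:B}(1), Harnack's inequality for $f_T$, and the Cauchy--Schwarz inequality.

The first average is a $G$-invariant current of odd degree on $D$.
It vanishes, since $G$ contains the geodesic symmetries.
The second average is the exterior derivative of the first, because $T$ is closed. So it vanishes too.
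But $T\wedge B_{f_T}$ is a positive measure. Hence it is zero for almost every $T$.

By Step~2 and Proposition~\ref{prop:B}(2), almost every $T\ne0$ is supported on one hyperplane $D_v$.
By the support theorem, it is a multiple of $[D_v]$.
\end{proof}

\section{The Lefschetz decomposition of small divisors}

We now apply Theorem~\ref{thm:limit} to two quadratic functions, and deduce Theorem~\ref{thm:index}.
The first is
\[
F(T)=\int_D\chi(o,\cdot)\;T\wedge\big(T^\flat+m_0^{-1}m_T\,\omega\big)\wedge\omega^{n-2}.
\]
It vanishes at every $[D_v]$ by \eqref{eq:model}.
If $T$ is an effective $\RR$-divisor on $X$, then the integral of $F(g^{-1}T)$ over $\Gamma\backslash G$ is $T\cdot T+E(T)$.
In view of \eqref{eq:NE}, every concentrated sequence of such divisors satisfies
\begin{equation}\label{eq:TT}
T_j\cdot T_j=-(1+o(1))\,E(T_j).
\end{equation}

Let $\Pi\subset\cC$ be the compact set of currents $[D_v]$ with $o\in D_v$.
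Let $\varrho$ be a bounded $K$-invariant metric defining the topology of $\cC$.

\begin{prop}\label{prop:BS}
Let $Z_j\subset X_j$ be prime divisors with $\deg Z_j/\Vol(X_j)\to0$. Then
\[
E(Z_j)=(1+o(1))\deg Z_j\qquad\text{and}\qquad Z_j\cdot Z_j=-(1+o(1))\deg Z_j .
\]
There are compact sets $Z_j^\circ\subset Z_j$, of volume $(1-o(1))\deg Z_j$, such that $\varrho(g^{-1}Z_j,\Pi)\to0$ uniformly for $go$ above $Z_j^\circ$.
\end{prop}

\begin{proof}
The sequence is concentrated by \eqref{eq:NE} and \eqref{eq:lelong}.
Corollary~\ref{cor:lower} and \eqref{eq:TT} give $E(Z_j)\le(1+o(1))\deg Z_j$.
In other words, the mean of $m_{Z_j}/m_0$ on $Z_j$ is at most $1+o(1)$.

For $x=go$ with $m_T(x)>0$, let $d_T(x)=\varrho\big(m_0\,g^{-1}T/m_T(x),\Pi\big)$.
The product $d_T(x)m_T(x)$, extended by zero, is jointly continuous in $T$ and $x$.
We apply Theorem~\ref{thm:limit} to
\[
F(T)=\int_D\chi(o,\cdot)\,d_T\,m_T\;T\wedge\omega^{n-1}.
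\]
Since $N(Z_j)^2\le C\deg Z_j$ and $m_{Z_j}\ge c$ on $Z_j$, we find that $d_{Z_j}\to0$ in probability on $Z_j$.

Suppose that $x_j=g_jo$ lies on $Z_j$, that $d_{Z_j}(x_j)\to0$, and that $m_{Z_j}(x_j)/m_0\to e<\infty$.
Then a subsequence of $g_j^{-1}Z_j$ converges to some $e[D_v]$.
By upper semicontinuity of Lelong numbers, $e\ge1$.
So $m_{Z_j}/m_0\ge1-o(1)$ on most of $Z_j$.
Its mean is at most $1+o(1)$, so it tends to $1$ in $L^1$ for the normalized volume.
All assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
We consider a sequence of families with $\varepsilon\to0$, and omit the index of the sequence.
Let $T=\sum_ia_iZ_i$, with $a_i\ge0$ and $\sum_ia_i^2\deg Z_i=1$.
The errors in Proposition~\ref{prop:BS} are uniform in $i$, since it applies to every choice of one divisor from each family.
By positivity,
\[
E(T)\ge\sum_ia_i^2E(Z_i)\ge1-o(1).
\]
By Cauchy--Schwarz, $(\deg T)^2\le\varepsilon\Vol(X)$.
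So the currents $T$ are concentrated, and \eqref{eq:TT} gives $T\cdot T\le-1+o(1)$.

The symmetric matrix with entries
\[
\frac{Z_i\cdot Z_l}{(\deg Z_i\deg Z_l)^{1/2}}+\delta_{il}
\]
has non-negative entries by Corollary~\ref{cor:lower}.
We have just shown that its quadratic form is at most $o(1)$ on unit vectors with non-negative coordinates.
Therefore its operator norm is $o(1)$.

Finally, for arbitrary $a_i\in\CC$ we have
\[
\Big\|\sum_ia_i[Z_i]_0\Big\|^2=-\sum_{i,l}a_i\bar a_l\,Z_i\cdot Z_l+\frac{|\sum_ia_i\deg Z_i|^2}{\Vol(X)} .
\]
The last term is at most $\varepsilon\sum_i|a_i|^2\deg Z_i$.
\end{proof}

\section{The degree gap}

In this section we pass from the approximate statement of Proposition~\ref{prop:BS} to the exact statement of Theorem~\ref{thm:gap}.

\subsection{Null directions}
Let $Y$ be a complex submanifold of dimension $d$ in $D$ or $X$, on which $Q$ has rank at least $3$ everywhere.
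This condition is automatic if $2d\ge n+3$, and in particular for divisors.
Let $\pi\colon\cP_Y\to Y$ be the variety of null tangent directions.
It has dimension $2d-2$, and its fibers are integral quadrics.

Let $\xi$ be the Chern form of the dual $\cO(1)$ of the tautological bundle on $\PP(T_X)$.
It is closed, and semipositive by \eqref{eq:curv}.
If $Y$ is a standard subdomain of type IV, then the restriction of $\xi$ to $\cP_Y$ has a one-dimensional kernel at $[w]$, namely the horizontal lift of $\bar w$.
By homogeneity, in that case
\begin{equation}\label{eq:mok}
\xi^{2d-2}=0\qquad\text{and}\qquad\pi_*\xi^{2d-3}=\gamma_d\,\omega^{d-1},\quad\text{with }\gamma_d>0 .
\end{equation}
This is the observation underlying Mok's integral formula \cite{Mok}.

For general $Y$, the second fundamental form in tube coordinates restricts to a holomorphic map
\[
\mathrm{II}\colon\cO(-2)\to\pi^*N_Y\qquad\text{on }\cP_Y .
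\]
It measures the second order contact of $Y$ with minimal discs, which are affine null lines in these coordinates. Hence it is intrinsic.

\begin{lemma}\label{lem:umbilic}
If $Y\subset D$ is connected and $\mathrm{II}\equiv0$, then $Y$ is contained in a linear subspace $\PP^{d+1}\subset\PP(V_\CC)$.
\end{lemma}

\begin{proof}
This is classical; see \cite{GH}.
The quadrics in the projective second fundamental form of $Y$ vanish on null vectors, so they are multiples of $Q|_Y$.
The partial derivatives of a cubic in the third fundamental form are then multiples of $Q|_Y$.
Since $Q|_Y$ has rank at least $2$, the cubic is zero.
So the second osculating space is a constant $\PP^{d+1}$.
\end{proof}

For a prime divisor $Z$ with canonical section $s$, we regard $\mathrm{II}$ as the section $w\mapsto\operatorname{Hess}(s)(w,w)$ of $\cO(2)\otimes\cO(Z)$.
To keep track of its size on $Z$ itself, we put
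\[
S=\operatorname{Hess}(s)\wedge Q\wedge(ds\cdot\epsilon_1)\wedge\dots\wedge(ds\cdot\epsilon_n)\ \in\ {\textstyle\bigwedge^{n+2}}\Sym^2\Omega ,
\]
where $\epsilon_1,\dots,\epsilon_n$ is the coordinate frame of $\Omega$.
At smooth points of $Z$, the form $\mathrm{II}$ determines $\operatorname{Hess}(s)$ modulo $Q$ and $ds\cdot\Omega$, and conversely.
So $S$ is a well-defined holomorphic section on all of $Z$ of the bundle
\[
\mathcal E\otimes\cO((n+1)Z),\qquad\mathcal E={\textstyle\bigwedge^{n+2}}\Sym^2\Omega\otimes(\det\Omega)^{-1}\otimes\cL^{-2}.
\]
It vanishes at a smooth point exactly when $\mathrm{II}$ vanishes on the fiber above it.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Replacing $X$ by a finite cover, and $Z$ by a component of its preimage, does not increase $\deg Z/\Vol(X)$.
So we may assume that $\Gamma\subset G$ is torsion-free.
Let $Z_j\subset X_j$ be prime divisors with $\deg Z_j/\Vol(X_j)\to0$.
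We must show that $Z_j$ is special for large $j$.
We drop the index, and write $\gamma=\gamma_{n-1}$.

\emph{Step 1: a cutoff function.}
Let $Z^\circ$ be as in Proposition~\ref{prop:BS}.
Let $\psi$ be the convolution of $\chi$ with the indicator function of the neighborhood of radius $2$ of $Z^\circ$.
Then $0\le\psi\le1$, the support of $\psi$ is compact, $\psi=1$ near $Z^\circ$, and $|dd^c\psi|\le C$.
Hence
\begin{equation}\label{eq:psi}
\int_Z\big(1-\psi+|dd^c\psi|\big)\,\omega^{n-1}=o(\deg Z).
\end{equation}

If divisors converge weakly to a smooth divisor of multiplicity one, then suitable local equations converge, and so the convergence is smooth.
Therefore $Z$ is smooth along the support of $\psi$, and converges there uniformly, with all derivatives, to hyperplanes.
By \eqref{eq:model} and \eqref{eq:mok}, uniformly on $Z\cap\operatorname{supp}\psi$,
\begin{equation}\label{eq:approx}
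Z^\flat|_Z=-\omega+o(1),\qquad\pi_*\xi^{2n-5}=\gamma\,\omega^{n-2}+o(1),\qquad\pi_*\xi^{2n-4}=o(1).
\end{equation}
Moreover, $\|ds\|$ is bounded above and below there, and $Q|_Z$ is uniformly non-degenerate.

\emph{Step 2: the section $S$ vanishes identically for large $j$.}
Suppose, after passing to a subsequence, that $S\not\equiv0$ for all $j$.
Let $h=\log\|S\|^2$, and write
\[
\log\|\mathrm{II}\|^2=\pi^*h+\ell\qquad\text{on }\cP_Z .
\]
On the support of $\psi$, the norm $\|S\|$ is comparable to the maximum of $\|\mathrm{II}\|$ on the fiber.
The logarithms of the norms of normalized sections of $\cO(2)$, on a compact family of smooth quadrics, are bounded in $L^1$.
So the fiber integrals of $|\ell|$ are uniformly bounded, however small $S$ may be.

By the Poincar\'e--Lelong formula, $dd^c\log\|\mathrm{II}\|^2+2\xi+Z^\flat\ge0$.
We multiply by $\psi\,\xi^{2n-5}$, integrate over $\cP_Z$, and use that $\xi$ is closed. This gives
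\begin{equation}\label{eq:key}
0\le\int_Z\psi\,dd^ch\wedge\pi_*\xi^{2n-5}+\int_{\cP_Z}\ell\,dd^c\psi\wedge\xi^{2n-5}+\int_{\cP_Z}\psi\,(2\xi+Z^\flat)\wedge\xi^{2n-5}.
\end{equation}
The second term is $o(\deg Z)$ by \eqref{eq:psi}.
The third is $(-\gamma+o(1))\deg Z$ by \eqref{eq:approx}.

To bound the first term, choose $C_0\ge n+1$ that bounds the curvature of $\mathcal E$. Then
\[
\Xi=dd^ch+C_0\,\omega+(n+1)Z^\flat
\]
is a positive current on $Z_{\rm reg}$.
By Lemma~\ref{lem:flux} and Proposition~\ref{prop:BS},
\[
\int_{Z_{\rm reg}}\Xi\wedge\omega^{n-2}\le C_0\deg Z+(n+1)\,Z\cdot Z=(C_0-n-1+o(1))\deg Z .
\]
By positivity and \eqref{eq:approx},
\[
\int_Z\psi\,\Xi\wedge\pi_*\xi^{2n-5}\le\big(\gamma(C_0-n-1)+o(1)\big)\deg Z .
\]
By \eqref{eq:psi} and \eqref{eq:approx}, the smooth part $C_0\omega+(n+1)Z^\flat$ of $\Xi$ already contributes $(\gamma(C_0-n-1)+o(1))\deg Z$ to the left-hand side.
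So the first term of \eqref{eq:key} is at most $o(\deg Z)$.
Now \eqref{eq:key} reads $0\le-\gamma+o(1)$, a contradiction.

\emph{Step 3: conclusion.}
Let $\widetilde Z$ be an irreducible component of the preimage of $Z$ in $D$.
By Step~2 and Lemma~\ref{lem:umbilic}, it lies in $v^\perp$ for some non-zero $v\in V_\CC$, unique up to scalars.
Since $Q|_Z$ is non-degenerate somewhere, $(v,v)\ne0$.
So the stabilizer of $\widetilde Z$ in $\Gamma$ fixes $v$ up to sign.

It follows that $z\mapsto(z,\bar v)^2$ defines a holomorphic section of $\cL^{-2}$ on the normalization of $Z$.
If $X$ is compact, this section is zero because $\cL$ is ample.
The same holds in general, since the Baily--Borel boundary has codimension at least $2$ in the closure of $Z$.
Hence $\bar v$ is proportional to $v$, and we may take $v$ real.
As $v^\perp$ meets $D$, the vector $v$ is positive, and $\widetilde Z=D_v$.
\end{proof}

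\section{Geometric applications}

\subsection{The pseudo-effective cone}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
Let $Z$ be a prime divisor, and let $t=\deg Z/\Vol(X)$.
By Corollary~\ref{cor:lower},
\[
\|[Z]_0\|^2=-Z\cdot Z+t^2\Vol(X)\le(t+t^2)\Vol(X).
\]
If $t\ge c_n$, then $[Z]\in\mathcal R$.
If $t<c_n$, then $Z$ is special by Theorem~\ref{thm:gap}. In that case $[Z]$ is an integral class in a fixed bounded set, so only finitely many classes occur.

The right-hand side of the asserted formula therefore contains all effective classes.
It is closed, because it is the cone over a compact convex set of classes of degree one.
\end{proof}

\subsection{Modular forms and covers}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
The divisor of a modular form of weight $k$ has class $k[\omega]$, and hence degree $k\Vol(X)$.
Each non-special component has degree at least $c_n\Vol(X)$. This proves (1).

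In a cover $X'$ of degree $e$, the preimage of $Z$ has degree $e\deg Z$.
Each of its components is non-special, and so has degree at least $c_n\Vol(X')=c_ne\Vol(X)$. This proves (2).
\end{proof}

\subsection{Submanifolds of higher codimension}

\begin{proof}[Proof of Theorem~\ref{thm:pinch}]
We may assume that $d<n$.
Let $\cM=N_Y\otimes\cL$.
By \eqref{eq:curv} and the curvature formula for quotient bundles, $\cM$ is Griffiths semipositive.
Its first Chern form dominates the term given by the second fundamental form of the K\"ahler metric.
Since $K_X=n\omega$, we have $K_Y=d\cdot\omega+c_1(\cM)$ in cohomology.
Put
\[
\delta=\frac{c_1(\cM)\cdot\omega^{d-1}}{\int_Y\omega^d}\ge0 .
\]
If $\delta=0$, then $Y$ is totally geodesic and the first alternative holds.
We must bound $\delta$ from below when it is not zero.

Suppose first that $\mathrm{II}\equiv0$.
By Lemma~\ref{lem:umbilic}, the universal cover of $Y$ maps into the section of the quadric by $U^\perp$, where $U\subset V_\CC$ has dimension $n-d$ and is invariant under $\pi_1(Y)$.
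That section is normal of dimension $d$, so the image lies in its smooth locus.
Then $\cM^\vee$ is the flat bundle defined by $U$, and $\delta=0$.

Otherwise $\mathrm{II}$ gives a non-zero map $\cO(-2)\otimes\cL\to\cM$ on the integral variety $\cP_Y$.
On a resolution, its image saturates to a line subbundle with nef quotient.
So $2\xi-\omega+c_1(\cM)$ is pseudo-effective there.
The class of $\cP_Y$ in $\PP(T_Y)$ is $2\xi-2\omega$, and $\xi$ is nef. Hence
\begin{equation}\label{eq:chern}
\int_{\PP(T_Y)}\big(2\xi-\omega+c_1(\cM)\big)(2\xi-2\omega)\,\xi^{2d-3}\ge0 .
\end{equation}

The real Chern classes of $X$ are universal multiples of powers of $\omega$.
So the left-hand side of \eqref{eq:chern} is the integral over $Y$ of a universal polynomial in $\omega$ and the Chern classes of $\cM$.
By \eqref{eq:mok}, the term that involves only $\omega$ is $-\gamma_d\int_Y\omega^d$.

Since $\cM$ is nef, every Chern monomial $c_J(\cM)$ of degree $l\ge1$ satisfies
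\[
0\le c_J(\cM)\cdot\omega^{d-l}\le c_1(\cM)^l\cdot\omega^{d-l}\le\delta^l\int_Y\omega^d ,
\]
by \cite[Corollary 2.6]{DPS} and the Khovanskii--Teissier inequalities.
Thus \eqref{eq:chern} gives $\gamma_d\le C(\delta+\dots+\delta^d)$, where $C$ depends only on $n$.
\end{proof}

\end{document}
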